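\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\A}{\mathcal{S}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\loc}{\mathrm{loc}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{assumption}[lemma]{Assumption}

\begin{document}
\title[The lower bound for the Allen--Cahn action]{A short proof of the lower
bound for the Allen--Cahn action functional}
\author{Claude}
\date{Autonomous unpublished manuscript}
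\subjclass[2020]{Primary 49J45; Secondary 49Q20, 35B25, 60F10}
\keywords{Allen--Cahn equation, action functional, sharp interface limit,
equipartition of energy, integral varifolds}

\begin{abstract}
Mugnai and R\"oger bounded the Allen--Cahn action from below, in the sharp
interface limit, by a propagation cost plus a nucleation cost. Their proof
rests on the R\"oger--Sch\"atzle theorem on the diffuse Willmore functional and
applies in two and three space dimensions. We give a short proof that uses only
textbook results and works in every dimension $n\geq2$. Its starting point is a
differential inequality for $\eps\partial_a u-\sqrt{2W(u)}$, where $a$ is a
fixed direction, which controls the positive part of the discrepancy after one
integration by parts.
\end{abstract}
\maketitle

\section{Introduction}

This note is concerned with the \emph{Allen--Cahn action functional}
\begin{equation}\label{eq:action}
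 \A_\eps(u):=\int_0^T\!\!\int_\Omega\Big(\sqrt\eps\,\partial_tu
 +\frac1{\sqrt\eps}\big(-\eps\Delta u+\frac1\eps W'(u)\big)\Big)^2dx\,dt,
\end{equation}
which measures how unlikely a path $u$ is for the Allen--Cahn equation with
small noise. Kohn, Otto, Reznikoff and Vanden-Eijnden \cite{KORV} proposed a
limit functional for $\eps\to0$. It charges an interface for the difference
between its velocity $v$ and its mean curvature $H$, and for any area that is
created instantaneously. Mugnai and R\"oger \cite{MR} proved the lower bound
\begin{equation}\label{eq:intro}
 \liminf_{\eps\to0}\A_\eps(u_\eps)\geq\int_{\Omega_T}|v-H|^2\,d\mu
 +4\A_{nuc}(\mu)
\end{equation}
for $n=2,3$. Here $\mu$ is the limit of the energy measures, and its
multiplicity is not restricted.

Their proof has two layers. The first is the forty-page paper of R\"oger and
Sch\"atzle \cite{RS}, which provides equipartition of energy, rectifiability
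and integrality at almost every fixed time. The second passes to space-time,
with separate limit arguments for the discrepancy, the curvature, the velocity
and the normality of the velocity. We replace both layers, and we use no result
of \cite{MR} or \cite{RS}.

The main new observation is the following. Let $F(u)=(1-u^2)/\sqrt2$ and
$w=-\eps\Delta u+W'(u)/\eps$. For a fixed unit vector $a$, the function
$h=\eps\partial_au-F(u)$ satisfies
\begin{equation}\label{eq:key}
 \eps^2\Delta h\geq(1+u^2)h-\sqrt2\,\eps uw-\eps^2\partial_aw
 \qquad\text{on }\{h>0\}.
\end{equation}
Testing with $h_+$ shows that the positive part of the discrepancy is bounded
in $L^1$ by a power of $\eps$. No pointwise bound on $u$ or $\nabla u$ is
needed. The rest of the proof consists of three short steps.
\begin{itemize}
\item A power of $\eps$ beats the factor $\log(1/\eps)$ that the monotonicity
formula loses between the scales $\eps$ and $1$. One application of that
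formula therefore gives both equipartition and a lower density bound.
\item For integrality we count the transitions along one well-chosen line.
\item One Cauchy--Schwarz inequality in space-time produces $v$ and $H$, the
normality of $v$, and the propagation term in \eqref{eq:intro}.
\end{itemize}

\subsection{Earlier work on the discrepancy and on integrality}
For bounded entire solutions of the stationary equation the discrepancy is
nonpositive by Modica's estimate \cite{Mo}, of which \eqref{eq:key} is a
directional variant. Chen \cite{Ch} obtained an integral version for forced
equations by a compactness argument, and a quantitative refinement of it is a
central step in \cite{RS}. The passage from such bounds to rectifiability, by
way of the stress tensor, monotonicity and Allard's theorem, is due to Ilmanen
\cite{Il} and Hutchinson and Tonegawa \cite{HT}. The integrality proofs in
\cite{HT,RS} separate the sheets of the interface with a monotonicity formula
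for slabs. Nagase and Tonegawa \cite{NT} gave another proof of the result of
\cite{RS} for $n=2$. Nguyen and Wang \cite{NW} treat all dimensions when the
diffuse mean curvature is bounded in $L^q$, $q>n-1$. For stable solutions there
is a different approach by De Rosa and Pigati \cite{DP}.

\subsection{Ideas taken from elsewhere}
Discarding bad centres with the Besicovitch theorem is a device of Allard
\cite{Al72}. Lemma \ref{lem:const} is a form of his strong constancy lemma
\cite{Al86}. We prove it with singular integrals as in \cite{DDG}; see
\cite{DR} for the projection approach to the integrality of varifolds. The
compactness in time goes back to \cite{KRT}, and the Riesz argument in Lemma
\ref{lem:cs} is the quadratic case of Hutchinson's measure-function pairs
\cite{Hu}. The formulation of the theorem, the estimate of the jumps, and the
final splitting of the action measure are those of \cite{MR}.

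\subsection{Organization}
Sections \ref{sec:not} and \ref{sec:flows} contain the setting and Section
\ref{sec:res} the statements. The time-independent result is proved in Sections
\ref{sec:rect} and \ref{sec:int}, and the lower bound in Section
\ref{sec:main}. A reader who prefers to take the time-independent result from
\cite{RS} needs only Section \ref{sec:main}. The three classical theorems that
we rely on are stated in the Appendix.

\section{Notation and Assumptions}\label{sec:not}

Let $n\geq2$, let $\Omega\subset\R^n$ be a bounded open set with Lipschitz
boundary, and put $\Omega_T:=(0,T)\times\Omega$ and $Q:=[0,T]\times\Ob$. The
parameter $\eps\in(0,1)$ runs through a sequence tending to zero, and
subsequences are not relabelled. Convergence of measures is weak-$*$
convergence, and $z_\pm:=\max(\pm z,0)$. We set
\[
 W(r):=\tfrac14(1-r^2)^2,\qquad F(r):=\tfrac1{\sqrt2}(1-r^2),\qquad
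 c_0:=\int_{-1}^1F(r)\,dr.
\]
Thus $W=F^2/2$, and $F$ is negative outside $[-1,1]$. For a function
$u=u_\eps$ we define the energy density, the discrepancy, the chemical
potential and the stress tensor by
\begin{align*}
 e&:=\frac\eps2|\nabla u|^2+\frac1\eps W(u),&
 \xi&:=\frac\eps2|\nabla u|^2-\frac1\eps W(u),\\
 w&:=-\eps\Delta u+\frac1\eps W'(u),&
 \TT&:=e\,I-\eps\nabla u\otimes\nabla u.
\end{align*}
These quantities depend on $\eps$, but we mostly omit the index, and we write
$F$ for $F(u)$. Direct computation gives
\begin{equation}\label{eq:stress}
 \dive\TT=w\nabla u,\qquad\tr\TT=(n-1)e-\xi,\qquad e=\xi+F^2/\eps.
\end{equation}
Each of $|\xi|$, $|F||\nabla u|$, $\eps|\nabla u|^2/2$ and $F^2/(2\eps)$ is at
most $e$.

\begin{assumption}\label{ass}
The functions $u_\eps$ are smooth on $Q$ and satisfy, with constants
independent of $\eps$,
\[
 \A_\eps(u_\eps)\leq\Lambda_1,\qquad\int_\Omega e_\eps(0,x)\,dx\leq\Lambda_2,
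 \qquad\nabla u_\eps\cdot\nu_\Omega=0\ \text{ on }[0,T]\times\partial\Omega.
\]
\end{assumption}

We introduce the measures
\[
 \mu_\eps^t:=e_\eps(t,\cdot)\LL^n,\qquad\mu_\eps:=e_\eps\LL^{n+1},\qquad
 \alpha_\eps:=\big(\sqrt\eps\,\partial_tu+w/\sqrt\eps\big)^2\LL^{n+1}
\]
and the energy flux $j:=-\eps\,\partial_tu\nabla u$. By the boundary condition,
every $\eta\in C^1(Q)$ satisfies
\begin{equation}\label{eq:balance}
 \frac d{dt}\int_\Omega\eta e\,dx=\int_\Omega\big(\partial_t\eta\,e
 +\nabla\eta\cdot j+\eta\,w\,\partial_tu\big)\,dx.
\end{equation}
Taking $\eta=1$ and expanding the square in \eqref{eq:action}, we find
\begin{equation}\label{eq:bounds}
 \int_{\Omega_T}\Big(\eps(\partial_tu)^2+\frac{w^2}\eps\Big)
 +2\sup_t\mu_\eps^t(\Ob)\leq C,\qquad
 \int_s^t\!\!\int_\Omega|j|\leq C\sqrt{t-s},
\end{equation}
with $C=C(\Lambda_1,\Lambda_2)$. The second bound follows from the first by the
Cauchy--Schwarz inequality.

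\section{$L^2$-flows}\label{sec:flows}

The limit evolutions belong to the following class from \cite{MR}.

\begin{definition}\label{def:flow}
Let $(\mu^t)$ be Radon measures on $\Ob$ such that $\mu=\LL^1\otimes\mu^t$ is a
Radon measure. Suppose that, for almost every $t$, the measure $\mu^t$ is
rectifiable in $\Omega$ with weak mean curvature in $L^2(\mu^t)$. A field
$v\in L^2(\mu;\R^n)$ is a \emph{generalized velocity} if
$v(t,x)\perp T_x\mu^t$ holds $\mu$-almost everywhere in $\Omega_T$ and, for
some $C$,
\begin{equation}\label{eq:flow}
 \Big|\int(\partial_t\eta+\nabla\eta\cdot v)\,d\mu\Big|\leq C\sup|\eta|
 \qquad\text{for all }\eta\in C^1_c((0,T)\times\Ob).
\end{equation}
If such a field exists and almost every $\mu^t$ is integer rectifiable in
$\Omega$, the family is an \emph{$L^2$-flow}.
\end{definition}

As in \cite{MR}, our measures are limits on $\Ob$. Any mass that they put on
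$\partial\Omega$ is included in the integral in \eqref{eq:flow}, whereas
tangent planes and curvature refer to the open set $\Omega$.

\section{Lower bound for the action functional}\label{sec:res}

\subsection{Compactness}
\begin{proposition}\label{prop:comp}
Under Assumption \ref{ass} there are Radon measures $\mu^t$ on $\Ob$ such that,
along a subsequence,
\[
 \mu_\eps^t\to\mu^t\ \text{ for every }t\in[0,T],\qquad
 \mu_\eps\to\mu:=\LL^1\otimes\mu^t\ \text{ on }Q.
\]
For $\psi\in C^1(\Ob)$ the function $t\mapsto\mu^t(\psi)$ has bounded
variation. The one-sided limits $\mu^{t\pm}$ exist, and they equal $\mu^t$ for
all $t\in(0,T)$ outside a countable set $S\subset(0,T)$.
\end{proposition}

With $\mu^{0-}:=\mu^0$ and $\mu^{T+}:=\mu^T$, the \emph{nucleation cost} is
\[
 \A_{nuc}(\mu):=\sum_{t\in S\cup\{0,T\}}
 \sup\big\{\mu^{t+}(\psi)-\mu^{t-}(\psi):\psi\in C^1(\Ob),\
 0\leq\psi\leq1\big\}.
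\]

\subsection{The interface at a fixed time}
For a rectifiable measure $\mu$ we denote by $\Pi(x)$ the orthogonal projection
onto the normal line $(T_x\mu)^\perp$. For $n=2,3$ the next theorem is due to
R\"oger and Sch\"atzle \cite{RS}.

\begin{theorem}\label{thm:static}
Let $U\subset\R^n$ be open, and let $u_\eps\in C^\infty(U)$ satisfy
\[
 \int_U\Big(e_\eps+\frac{w_\eps^2}\eps\Big)\leq\Lambda,\qquad
 \mu_\eps:=e_\eps\LL^n\to\mu\ \text{ in }U.
\]
Then
\begin{enumerate}[\rm(i)]
\item $\xi_\eps\to0$ in $L^1_\loc(U)$;
\item $\mu$ is rectifiable, and
$\eps\nabla u_\eps\otimes\nabla u_\eps\,\LL^n\to\Pi\mu$ in $U$;
\item $c_0^{-1}\mu$ is integer rectifiable.
\end{enumerate}
\end{theorem}

\subsection{Lower estimate of the action}
For $n=2,3$, part (c) below is the main theorem of \cite{MR}. Parts (a) and (b)
are the results of that paper which identify $H$ and $v$.

\begin{theorem}\label{thm:main}
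Let Assumption \ref{ass} hold, and let $\mu$, $\mu^t$ and $S$ be as in
Proposition \ref{prop:comp}. There are a subsequence realizing
$\liminf\A_\eps(u_\eps)$ and fields $v,H\in L^2(\mu;\R^n)$ such that
\begin{equation}\label{eq:vH}
 -\eps\,\partial_tu_\eps\nabla u_\eps\,\LL^{n+1}\to v\mu,\qquad
 w_\eps\nabla u_\eps\,\LL^{n+1}\to H\mu\qquad\text{on }Q,
\end{equation}
and the following statements hold.
\begin{enumerate}[\rm(a)]
\item For almost every $t$ the measure $c_0^{-1}\mu^t$ is integer rectifiable
in $\Omega$ with weak mean curvature $H(t,\cdot)$. Moreover,
$\int_{\Omega_T}|H|^2d\mu\leq\liminf\int_{\Omega_T}w_\eps^2/\eps$.
\item The family $(c_0^{-1}\mu^t)$ is an $L^2$-flow with generalized velocity
$v$. Moreover,
$\int_{\Omega_T}|v|^2d\mu\leq\liminf\int_{\Omega_T}\eps(\partial_tu_\eps)^2$.
\item We have
\[
 \liminf_{\eps\to0}\A_\eps(u_\eps)\geq\int_{\Omega_T}|v-H|^2\,d\mu
 +4\A_{nuc}(\mu).
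\]
\end{enumerate}
\end{theorem}

\section{Proof of Theorem \ref{thm:static}: equipartition and rectifiability}
\label{sec:rect}

In this section $K\subset U$ is an arbitrary compact set. Constants $C$ depend
only on $n$, $\Lambda$, $K$ and $U$. We put $\sigma:=2/(n+1)$.

\subsection{The positive part of the discrepancy}
\begin{lemma}\label{lem:apriori}
We have
\begin{gather}
 \int_K(1+u^2)\frac{F_-^2}\eps\leq C\eps^2,\qquad
 \int_K\xi_+\leq C\eps^\sigma,\label{eq:small}\\
 \int_K\Big(\frac{|F|}\eps+\eps^3|D^2u|^2\Big)\leq C.\label{eq:bdd}
\end{gather}
\end{lemma}

\begin{proof}
Fix a unit vector $a$, and set $p:=\eps\partial_au$ and $h=h_a:=p-F$. We have
$\eps^2\Delta u=W'-\eps w$, $W'=-\sqrt2\,uF$ and $W''=2u^2-\sqrt2F$. Hence
\begin{align}
 \eps^2\Delta F&=2u^2F-\sqrt2\,\eps^2|\nabla u|^2+\sqrt2\,\eps uw,
 \label{eq:F}\\
 \eps^2\Delta p&=(2u^2-\sqrt2F)p-\eps^2\partial_aw.\notag
\end{align}
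Subtracting and using $\eps^2|\nabla u|^2\geq p^2$, we obtain
\[
 \eps^2\Delta h\geq(2u^2+\sqrt2\,p)h-\sqrt2\,\eps uw-\eps^2\partial_aw.
\]
Where $h>0$ we have $\sqrt2\,p>1-u^2$, so \eqref{eq:key} holds.

Let $\varphi\in C_c^\infty(U;[0,1])$ equal $1$ on $K$. We multiply
\eqref{eq:key} by $\varphi^2h_+/\eps$ and integrate by parts:
\begin{multline*}
 \int\varphi^2\Big(\eps|\nabla h_+|^2+(1+u^2)\frac{h_+^2}\eps\Big)\\
 \leq\int\Big(\sqrt2\,\varphi^2uwh_+-\eps w\,\partial_a(\varphi^2h_+)
 -2\eps\varphi h_+\nabla\varphi\cdot\nabla h_+\Big).
\end{multline*}
Young's inequality and $h^2/\eps\leq4e$ give
\begin{equation}\label{eq:h}
 \int_K(1+u^2)\frac{h_+^2}\eps
 \leq C\eps^2\int\Big(\varphi^2\frac{w^2}\eps
 +|\nabla\varphi|^2\frac{h_+^2}\eps\Big)\leq C\eps^2.
\end{equation}
Since $-F\leq\max(h_a,h_{-a})$, the first bound in \eqref{eq:small} follows.

Next let $A$ be an $\eps^\sigma$-net in the unit sphere with at most
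$C\eps^{\sigma(1-n)}$ points. Then
$\eps|\nabla u|-F\leq\eps^\sigma\,\eps|\nabla u|+\max_{a\in A}h_a$, and
\eqref{eq:h} yields
\[
 \int_K\frac{(\eps|\nabla u|-F)_+^2}\eps
 \leq C\big(\eps^{2\sigma}+\eps^{2+\sigma(1-n)}\big)=2C\eps^{2\sigma}.
\]
We have $2\eps\xi=(\eps|\nabla u|-F)(\eps|\nabla u|+F)$. Both factors are
positive where $\xi>0$, and $(\eps|\nabla u|+F)^2/\eps\leq4e$. So the
Cauchy--Schwarz inequality gives the second bound in \eqref{eq:small}.

To prove \eqref{eq:bdd}, insert $u^2F=F-\sqrt2F^2$ into \eqref{eq:F} and test
with $\varphi/\eps$:
\[
 2\int\varphi\frac F\eps\leq\int\big(\eps|F||\Delta\varphi|+C\varphi e
 +\sqrt2\,\varphi|uw|\big)\leq C.
\]
Here we used that $F$, $u$ and $w$ are bounded in $L^2_\loc$. Since
$|F|=F+2F_-$, and $F_-/\eps$ is bounded in $L^2_\loc$ by \eqref{eq:small}, the
function $|F|/\eps$ is bounded in $L^1(K)$. Finally
$W'(u)^2=2u^2F^2\leq2F^2+2u^2F_-^2$. Hence
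$\eps^3|\Delta u|^2\leq2\eps w^2+2W'(u)^2/\eps$ is bounded in $L^1_\loc$. The
interior estimate of $\|D^2u\|_{L^2}$ by $\|\Delta u\|_{L^2}$ and
$\|\nabla u\|_{L^2}$ completes the proof.
\end{proof}

\subsection{Density at scale $\eps$}
\begin{lemma}\label{lem:eps}
For $\delta\in(0,1)$ let
$Z_\eps:=\{x\in K:\mu_\eps(B_\eps(x))<\delta\eps^{n-1}\}$. Then
\[
 \limsup_{\eps\to0}\mu_\eps(Z_\eps)\leq C\delta^{1/(n+1)}.
\]
\end{lemma}

\begin{proof}
Tile $\R^n$ by cubes of diameter $\eps/2$. A cube $P$ that meets $Z_\eps$ has
$\mu_\eps(P)\leq\delta\eps^{n-1}$. The function $g:=F_+^2$ vanishes where
$|u|\geq1$, so $|\nabla g|+g/\eps\leq Ce$. The Sobolev inequality on $P$ gives
\[
 \int_Pg^{n/(n-1)}\leq C\mu_\eps(P)^{n/(n-1)}
 \leq C\delta^{1/(n-1)}\eps\,\mu_\eps(P).
\]
For $\tau>0$ we have $F_+^2\leq\tau F_++\tau^{-2/(n-1)}g^{n/(n-1)}$. We sum
over the cubes, use \eqref{eq:bdd} and take $\tau=\delta^{1/(n+1)}$. This gives
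$\int_{Z_\eps}F_+^2/\eps\leq C\delta^{1/(n+1)}$. The claim follows because
$e\leq F_+^2/\eps+F_-^2/\eps+\xi_+$, and the last two terms tend to zero in
$L^1(K)$ by \eqref{eq:small}.
\end{proof}

\subsection{Monotonicity}
\begin{proof}[Proof of Theorem \ref{thm:static}\,{\rm(i), (ii)}]
Fix $0<R<\min\{1,\frac12\dist(K,\partial U)\}$, with $R$ depending only on $K$
and $U$, and fix $\delta\in(0,1)$. Let $G_\eps$ be the set of all
$x\in K\setminus Z_\eps$ such that
\[
 \int_{B_r(x)}\big(|w||\nabla u|+\eps^{-\sigma}\xi_+\big)
 \leq\frac1\delta\,\mu_\eps(B_r(x))\qquad\text{for all }r\in[\eps,R].
\]
The integrand is bounded in $L^1_\loc(U)$ by \eqref{eq:small}. By the covering
theorem (T1) of the Appendix, the points of $K$ that violate this condition
have $\mu_\eps$-measure at most $C\delta$. With Lemma \ref{lem:eps} we get
\begin{equation}\label{eq:good}
 \limsup_{\eps\to0}\mu_\eps(K\setminus G_\eps)\leq C\delta^{1/(n+1)}.
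\end{equation}

Let $x\in G_\eps$, $B_r:=B_r(x)$ and $m(r):=\mu_\eps(B_r)$. Apply the
divergence theorem in $B_r$ to the field $y\mapsto\TT(y)(y-x)$. By
\eqref{eq:stress} and $\TT\leq eI$,
\[
 rm'(r)\geq(n-1)m(r)-\int_{B_r}\xi-r\int_{B_r}|w||\nabla u|.
\]
For $\eps\leq r\leq R$ the definition of $G_\eps$ turns this into
\[
 \frac d{dr}\log\frac{m(r)}{r^{n-1}}\geq\frac1{r\,m(r)}\int_{B_r}\xi_-
 -\frac1\delta\Big(1+\frac{\eps^\sigma}r\Big).
\]
We have $m(\eps)\geq\delta\eps^{n-1}$, and $\eps^\sigma\log(1/\eps)\leq1$ for
small $\eps$. Integration from $\eps$ to $r$ therefore gives
\begin{equation}\label{eq:mono}
 \log\frac{m(r)}{\delta r^{n-1}}+\frac2\delta
 \geq\int_\eps^r\Big(\frac1{m(\rho)}\int_{B_\rho}\xi_-\Big)\frac{d\rho}\rho
 \geq0\qquad(\eps\leq r\leq R).
\end{equation}

\emph{Equipartition.} For $r=R$ the left-hand side of \eqref{eq:mono} is at
most a constant $C_\delta$ independent of $x$ and $\eps$. So every
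$x\in G_\eps$ is the centre of a ball $B_\rho$, $\rho\leq R$, with
\[
 \int_{B_\rho}\xi_-\leq\frac{C_\delta}{\log(R/\eps)}\,\mu_\eps(B_\rho).
\]
By (T1), $\int_{G_\eps}\xi_-\to0$. On $K\setminus G_\eps$ we use $\xi_-\leq e$
and \eqref{eq:good}, and then we let $\delta\to0$. Together with
\eqref{eq:small} this proves (i).

\emph{Lower density.} Let $G$ be the closed set of all limits of sequences
$x_k\in G_{\eps_k}$ with $\eps_k\to0$. By \eqref{eq:mono},
\[
 \mu\big(\overline B_{2r}(x)\big)\geq\delta\exp(-2/\delta)\,r^{n-1}
 \qquad\text{for }x\in G,\ 0<r\leq R.
\]
A compact subset of the open set $\operatorname{int}K\setminus G$ misses
$G_\eps$ for small $\eps$. Hence \eqref{eq:good} implies
$\mu(\operatorname{int}K\setminus G)\leq C\delta^{1/(n+1)}$. Since $\delta$ and
$K$ are arbitrary, $\mu$ has positive lower $(n-1)$-density almost everywhere.

\emph{Rectifiability.} Let $\nu_\eps:=\nabla u/|\nabla u|$, extended by a fixed
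unit vector where $\nabla u=0$. Then
$\eps\nabla u\otimes\nabla u=(e+\xi)\,\nu_\eps\otimes\nu_\eps$. Let $V$ be any
subsequential limit of the varifolds
$f\mapsto\int f(x,I-\nu_\eps\otimes\nu_\eps)\,d\mu_\eps$. Its weight is $\mu$.
By (i) and \eqref{eq:stress}, its first variation at $X\in C^1_c(U;\R^n)$ is
\[
 \lim_{\eps\to0}\int\TT:DX=-\lim_{\eps\to0}\int w\nabla u\cdot X
 \leq\sqrt2\,\Lambda\sup|X|.
\]
By Allard's theorem (T2), $\mu$ is rectifiable and
$V(f)=\int f(x,I-\Pi(x))\,d\mu$. The limit is thus independent of the
subsequence, and (ii) follows from (i).
\end{proof}

\section{Proof of Theorem \ref{thm:static}: integrality}\label{sec:int}

We need one lemma for the tangential directions and one for the normal
direction. Let $D_\rho$ be the open ball of radius $\rho$ about $0$ in $\R^d$,
where $d:=n-1$.

\begin{lemma}\label{lem:const}
Let $f_\eps$, $A_\eps$ and $b_\eps$ be smooth scalar, matrix and vector fields
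on $D_2$ with $\nabla f_\eps=\dive A_\eps+b_\eps$. Suppose that
$A_\eps,b_\eps\to0$ in $L^1(D_2)$ and that $f_\eps\LL^d\to\theta\LL^d$ for a
constant $\theta$. Then $f_\eps\to\theta$ in measure on $D_1$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the fundamental solution of $\Delta$ in $\R^d$. Let
$\zeta\in C_c^\infty(D_2)$ equal $1$ near $\overline D_1$. Every
$g\in C_c^\infty(\R^d)$ equals $\nabla\Gamma*\nabla g$, where the convolution
includes the scalar product. Hence
\[
 \zeta(f_\eps-\theta)=\nabla\Gamma*\dive(\zeta A_\eps)
 +\nabla\Gamma*(\zeta b_\eps-A_\eps\nabla\zeta)
 +\nabla\Gamma*\big((f_\eps-\theta)\nabla\zeta\big).
\]
The first term tends to zero in measure by the weak $L^1$ estimate (T3). The
second tends to zero in $L^1(D_1)$, because $\nabla\Gamma\in L^1_\loc$. The
third tends to zero at every $y\in D_1$, because
$\nabla\Gamma(y-\cdot)\cdot\nabla\zeta\in C_c(D_2)$.
\end{proof}

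\begin{lemma}\label{lem:line}
Let $g=g_\eps$ be smooth functions on compact intervals $I_\eps$ of length at
least $1$, and write $F=F(g)$. Suppose that $F\to0$ at the endpoints of
$I_\eps$, and that
\[
 \int_{I_\eps}\frac{|F^2-\eps^2g'^2|+F_-^2}\eps\to0,\qquad
 \int_{I_\eps}\Big(\frac{|F|}\eps+\eps^3g''^2\Big)\leq M,\qquad
 \int_{I_\eps}\frac{F^2}\eps\to\theta.
\]
Then $\theta$ is an integer multiple of $c_0$.
\end{lemma}

\begin{proof}
Fix $\delta\in(0,\frac12)$, and define $\gamma\in(0,1)$ by $F(\gamma)=\delta$.
We claim that for small $\eps$ the set $J_\eps:=\{F>\delta\}=\{|g|<\gamma\}$
contains no critical point of $g$. If $s_0$ is such a point, then for
$s\in I_\eps$ with $|s-s_0|\leq\tau\eps$ the bound on $g''$ gives
\[
 \eps|g'(s)|\leq\sqrt{M\tau},\qquad|g(s)-g(s_0)|\leq\tau\sqrt{M\tau}.
\]
For a small $\tau=\tau(\delta,M)$ it follows that
$F^2-\eps^2g'^2\geq\delta^2/2$ on an interval of length $\tau\eps$. This
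contradicts the first integral condition when $\eps$ is small.

For small $\eps$ the endpoints of $I_\eps$ are not in $J_\eps$. So on each
component of $J_\eps$ the function $g$ runs monotonically from one of the
values $\pm\gamma$ to the other. If $k_\eps$ is the number of components, then
\[
 \int_{J_\eps}F|g'|=k_\eps c_\delta,\qquad
 c_\delta:=\int_{-\gamma}^\gamma F(r)\,dr.
\]
On $J_\eps$ we have $\big|F^2-\eps F|g'|\big|\leq|F^2-\eps^2g'^2|$, and outside
$J_\eps$ we have $F^2\leq\delta|F|+F_-^2$. Therefore
$\limsup_{\eps\to0}|\theta-k_\eps c_\delta|\leq M\delta$. Since
$c_\delta\to c_0$ as $\delta\to0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:static}\,{\rm(iii)}]
\emph{Step 1: blow-up.} We may assume that $\eps^{-1}w^2\LL^n$ converges to a
measure $\beta$. At $\mu$-almost every point $x_0$ the measure $\mu$ has a
tangent plane with multiplicity $\theta>0$, and by (T1) the ratio
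$\beta(\overline B_r(x_0))/\mu(\overline B_r(x_0))$ stays bounded as $r\to0$.
We fix such a point and show that $\theta\in c_0\N$.

Replace $u_\eps$ by $u_\eps(x_0+r\,\cdot)$ and $\eps$ by $\eps/r$. This
multiplies the energy of corresponding sets by $r^{1-n}$, and the integral of
$w^2/\eps$ by $r^{3-n}$. Note that $r^{3-n}\beta(\overline B_{4r}(x_0))\to0$.
Choosing a diagonal sequence and rotating, we may thus assume that the
hypotheses of the theorem hold with $U=B_4(0)$ and
\[
 \mu=\theta\,\Ha^{n-1}\llcorner\{s=0\},\qquad x=(y,s)\in\R^d\times\R.
\]
Parts (i) and (ii), applied to the new sequence, give
\begin{equation}\label{eq:flat}
 |\xi|+\eps|\nabla_yu|^2\to0\quad\text{in }L^1(D_2\times(-1,1)).
\end{equation}

\emph{Step 2: choice of a line.} The energy in
$D_2\times\{\frac12\leq|s|\leq1\}$ tends to zero. So there are
$\ell=\ell_\eps\in(\frac12,1)$ such that
$e(\cdot,\ell)+e(\cdot,-\ell)\to0$ in $L^1(D_2)$. The functions
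$f_\eps(y):=\int_{-\ell}^\ell e(y,s)\,ds$ satisfy $f_\eps\LL^d\to\theta\LL^d$.
Integrating the first $d$ components of $\dive\TT=w\nabla u$ in $s$, we get
$\nabla f_\eps=\dive A_\eps+b_\eps$, where
\[
 A_\eps=\int_{-\ell}^\ell\eps\nabla_yu\otimes\nabla_yu\,ds,\qquad
 b_\eps=\int_{-\ell}^\ell w\nabla_yu\,ds
 +\Big[\eps\,\partial_su\nabla_yu\Big]_{s=-\ell}^{s=\ell}.
\]
Both tend to zero in $L^1(D_2)$, by \eqref{eq:flat}, the Cauchy--Schwarz
inequality and the choice of $\ell$. By Lemma \ref{lem:const},
$f_\eps\to\theta$ in measure on $D_1$.

Now \eqref{eq:flat}, Lemma \ref{lem:apriori} and Chebyshev's inequality provide
points $y_\eps\in D_1$ and a constant $M$ such that, at $y=y_\eps$,
\begin{gather*}
 |f_\eps(y)-\theta|+e(y,\ell)+e(y,-\ell)
 +\int_{-\ell}^\ell\Big(|\xi|+\eps|\nabla_yu|^2+\frac{F_-^2}\eps\Big)ds\to0,\\
 \int_{-\ell}^\ell\Big(\frac{|F|}\eps+\eps^3(\partial_s^2u)^2\Big)ds\leq M.
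\end{gather*}
Indeed, for large $M$ the second condition holds on at least half of $D_1$,
while the quantity in the first tends to zero in measure. We have
\[
 F^2/\eps=e-\xi\leq2e,\qquad
 |F^2-\eps^2(\partial_su)^2|/\eps\leq2|\xi|+\eps|\nabla_yu|^2.
\]
So Lemma \ref{lem:line} applies to $g_\eps:=u_\eps(y_\eps,\cdot)$ on
$[-\ell,\ell]$, and it shows that $\theta\in c_0\N$.
\end{proof}

\section{Proofs of Proposition \ref{prop:comp} and Theorem \ref{thm:main}}
\label{sec:main}

\begin{proof}[Proof of Proposition \ref{prop:comp}]
By \eqref{eq:balance} and \eqref{eq:bounds}, the function
$t\mapsto\mu_\eps^t(\psi)$ has supremum and variation at most
$C\|\psi\|_{C^1}$. Apply Helly's selection theorem to countably many
$\psi_i\in C^1(\Ob)$ that are dense in $C^0(\Ob)$. As the masses are uniformly
bounded, we obtain $\mu_\eps^t\to\mu^t$ for every $t$ along one subsequence.
The bound on the variation passes to the limit, so the limits $\mu^{t\pm}$
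exist. We take for $S$ the set of times in $(0,T)$ at which some $\mu^t(\psi_i)$
is discontinuous. Dominated convergence gives $\mu_\eps\to\LL^1\otimes\mu^t$.
\end{proof}

Let $m_\eps(t):=\int_\Omega w_\eps^2(t,x)/\eps\,dx$. By \eqref{eq:bounds} and
Fatou's lemma, $\liminf m_\eps(t)<\infty$ for almost every $t$. For these $t$,
Theorem \ref{thm:static} shows that $c_0^{-1}\mu^t$ is integer rectifiable in
$\Omega$. Let $\Pi(t,x)$ be the projection onto $(T_x\mu^t)^\perp$. It agrees
$\mu$-almost everywhere with a Borel function of $(t,x)$. Indeed, for a
continuous cut-off function $\chi$ we have
\[
 I-\Pi=\lim_{r\to0}\frac{(n-1)M_r}{\tr M_r},\qquad
 M_r(t,x):=\int\chi\Big(\frac{|y-x|}r\Big)(y-x)\otimes(y-x)\,d\mu^t(y).
\]

\begin{lemma}\label{lem:tensor}
We have $\eps\nabla u\otimes\nabla u\,\LL^{n+1}\to\Pi\mu$ in $\Omega_T$.
\end{lemma}

\begin{proof}
For $\Phi\in C_c(\Omega_T;\R^{n\times n})$ the functions
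\[
 d_\eps(t):=\Big|\int_\Omega\Phi:\eps\nabla u\otimes\nabla u\,dx
 -\int_\Omega\Phi:\Pi\,d\mu^t\Big|
\]
are uniformly bounded. By Theorem \ref{thm:static}(ii), $d_\eps(t)\to0$ along
every subsequence on which $m_\eps(t)$ is bounded. Hence, for each $\delta>0$,
we have $(d_\eps-\delta m_\eps)_+\to0$ almost everywhere. Dominated convergence
and \eqref{eq:bounds} give $\limsup\int_0^Td_\eps\,dt\leq C\delta$.
\end{proof}

\begin{lemma}\label{lem:cs}
Let $f_\eps\in L^2(\Omega_T)$ be such that $f_\eps^2\LL^{n+1}\to\beta$ and
$\sqrt\eps f_\eps\nabla u\,\LL^{n+1}\to\lambda$ on $Q$. Then $\lambda=Y\mu$
with $Y\in L^2(\mu;\R^n)$, and in $\Omega_T$ we have $Y=\Pi Y$ and
$|Y|^2\mu\leq\beta$.
\end{lemma}

\begin{proof}
For $X\in C(Q;\R^n)$, the Cauchy--Schwarz inequality gives
\[
 \Big|\int\sqrt\eps f_\eps\nabla u\cdot X\Big|^2
 \leq\int_{\operatorname{supp}X}f_\eps^2\ \int\eps(X\cdot\nabla u)^2.
\]
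As $\eps|\nabla u|^2\leq2e$, we get
$|\lambda(X)|^2\leq2\beta(Q)\int|X|^2d\mu$. So $\lambda=Y\mu$ by the Riesz
representation theorem. If $X$ has compact support in an open set
$O\subset\Omega_T$, then Lemma \ref{lem:tensor} gives the sharper bound
\[
 \Big|\int X\cdot Y\,d\mu\Big|^2\leq\beta(O)\int|\Pi X|^2\,d\mu.
\]
By density this holds for all $X\in L^2(\mu;\R^n)$ that vanish outside $O$. The
choice $X=1_O(Y-\Pi Y)$ shows that $Y=\Pi Y$. The choice $X=1_OY$ shows that
$\int_O|Y|^2d\mu\leq\beta(O)$, and outer regularity extends this to Borel sets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Pass to a subsequence that realizes $\liminf\A_\eps(u_\eps)$ and along which
the hypotheses of Lemma \ref{lem:cs} hold for the three choices
\[
 f_\eps=-\sqrt\eps\,\partial_tu,\qquad f_\eps=w/\sqrt\eps,\qquad
 f_\eps=-\sqrt\eps\,\partial_tu-w/\sqrt\eps.
\]
This is possible by \eqref{eq:bounds}. In particular $\alpha_\eps$ converges on
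$Q$ to a measure $\alpha$ with $\alpha(Q)=\liminf\A_\eps(u_\eps)$. The first
two choices give the fields $v$ and $H$ in \eqref{eq:vH}, the $L^2$ bounds in
(a) and (b), and the normality of $v$. By linearity the third gives the field
$v-H$, so that
\begin{equation}\label{eq:prop}
 |v-H|^2\mu\leq\alpha\qquad\text{in }\Omega_T.
\end{equation}

(a) By Lemma \ref{lem:tensor}, $\TT\LL^{n+1}\to(I-\Pi)\mu$ in $\Omega_T$.
Passing to the limit in $\dive\TT=w\nabla u$, we find
\[
 \int(I-\Pi):D_xX\,d\mu=-\int H\cdot X\,d\mu
 \qquad\text{for }X\in C^1_c(\Omega_T;\R^n).
\]
Take $X=\zeta(t)X_i(x)$, where $\zeta\in C_c^1(0,T)$ is arbitrary and $(X_i)$
is a countable dense family in $C^1_c(\Omega;\R^n)$. It follows that
$H(t,\cdot)$ is the weak mean curvature of $\mu^t$ for almost every $t$.

(b) Integrate \eqref{eq:balance} over $(0,T)$ and let $\eps\to0$. Since
$w\,\partial_tu$ is bounded in $L^1(\Omega_T)$ by \eqref{eq:bounds}, we obtain
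\eqref{eq:flow}.

(c) Let $\psi\in C^1(\Ob)$ with $0\leq\psi\leq1$. Then
$4\psi\,w\,\partial_tu\leq(\sqrt\eps\,\partial_tu+w/\sqrt\eps)^2$. For
$0\leq s<t\leq T$, \eqref{eq:balance} and \eqref{eq:bounds} therefore give, in
the limit $\eps\to0$,
\[
 4\big(\mu^t(\psi)-\mu^s(\psi)\big)
 \leq\alpha([s,t]\times\Ob)+C\sup|\nabla\psi|\,\sqrt{t-s}.
\]
Let $t_0\in S':=S\cup\{0,T\}$. We let $s\uparrow t_0$ and $t\downarrow t_0$,
keeping $s=0$ if $t_0=0$ and $t=T$ if $t_0=T$. This yields
$4(\mu^{t_0+}(\psi)-\mu^{t_0-}(\psi))\leq\alpha(\{t_0\}\times\Ob)$. Taking the
supremum over $\psi$ and summing over $t_0$, we get
\[
 4\A_{nuc}(\mu)\leq\alpha(S'\times\Ob).
\]
The set $S'\times\Ob$ is $\mu$-null, because $S'$ is countable. So
\eqref{eq:prop} implies
\[
 \int_{\Omega_T}|v-H|^2\,d\mu\leq\alpha\big(Q\setminus(S'\times\Ob)\big).
\]
Adding the last two inequalities proves (c).
\end{proof}

\section{Conclusions}

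The restriction $n\leq3$ in \cite{MR} is inherited from \cite{RS}. It does not
arise here, because we need no density bound that is uniform over all centres:
\eqref{eq:mono} is used only outside a set of small energy. In particular
Theorem \ref{thm:static} extends the rectifiability and integrality theorems of
\cite{RS} to $n\geq4$, a range in which the lower bound for the diffuse
Willmore functional is listed as open in \cite{BFP}.

We use the same quartic potential as \cite{MR}, and its form enters the
computation leading to \eqref{eq:key}. We do not address the upper bound that
would be needed for the Gamma-convergence of $\A_\eps$.

\appendix
\section{Rectifiable measures and classical tools}

A Radon measure $\mu$ on an open set $U\subset\R^n$ has the \emph{tangent
plane} $T_x\mu$ with \emph{multiplicity} $\theta>0$ at $x$ if $T_x\mu$ is a
hyperplane through the origin and
$r^{1-n}\mu(x+r\,\cdot)\to\theta\Ha^{n-1}\llcorner T_x\mu$ as $r\to0$. It is
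\emph{rectifiable} if this holds $\mu$-almost everywhere, and \emph{integer
rectifiable} if moreover $\theta\in\N$ almost everywhere. It has \emph{weak
mean curvature} $H$ if $\int(I-\Pi):DX\,d\mu=-\int H\cdot X\,d\mu$ for all
$X\in C^1_c(U;\R^n)$.

A \emph{varifold} $V$ is a Radon measure on the pairs $(x,P)$, where $x\in U$
and $P$ is the orthogonal projection onto a hyperplane. Its \emph{weight} is
its marginal on $U$, and its \emph{first variation} is the functional
$X\mapsto\int P:DX(x)\,dV(x,P)$.

Besides the Sobolev inequality, the interior $H^2$ estimate and elementary
measure theory, we use the following results.

\begin{enumerate}[(T1)]
\item \emph{Besicovitch} \cite[Theorems 2.7 and 2.12]{Ma}. Let $\lambda$ and
$\kappa$ be Radon measures. Suppose that each point of a bounded Borel set $E$
is the centre of a closed ball $B\subset E'$ of radius at most $1$ with
$\lambda(B)\leq c\,\kappa(B)$. Then $\lambda(E)\leq C(n)\,c\,\kappa(E')$. (Open
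balls serve equally well for absolutely continuous measures.) Also, for any two
Radon measures, $\lambda(\overline B_r(x))/\kappa(\overline B_r(x))$ has a
finite limit as $r\to0$ for $\kappa$-almost every $x$.

\item \emph{Allard's rectifiability theorem} \cite[5.5]{Al72},
\cite[Theorem 42.4]{Si}. Let $V$ be a varifold whose first variation is bounded
by $C\sup|X|$. Suppose that its weight $\mu$ satisfies
$\liminf_{r\to0}r^{1-n}\mu(B_r(x))>0$ for $\mu$-almost every $x$. Then $\mu$ is
rectifiable and $V(f)=\int f(x,I-\Pi(x))\,d\mu(x)$.

\item \emph{Calder\'on--Zygmund} \cite[Chapters II and III]{St}. Let $\Gamma$
be the fundamental solution of $\Delta$ in $\R^d$. For
$g\in C_c^\infty(\R^d)$ and $\tau>0$,
\[
 \LL^d\big(\{|\partial_i\Gamma*\partial_jg|>\tau\}\big)
 \leq C(d)\,\|g\|_{L^1}/\tau.
\]
For $d=1$ the operator is the identity.
\end{enumerate}

\end{document}
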